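# Local zeta functions in four variables over fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Igusa's local zeta function $Z(s,f,\chi)$ is rational for every polynomial $f$ in four variables, every character $\chi$, and every local field of positive characteristic. No non-degeneracy condition is imposed and no prime is excluded. The same holds for forms in five variables and for the Poincaré series of any system of congruences in four variables. The proof does not resolve the hypersurface inside its ambient space. It integrates out one variable by means of additive polynomials, and then reduces the resulting congruences of Artin–Schreier type by weighted dilatations.

## 1. Introduction

Throughout, $K=\mathbb F_q((\pi))$ has characteristic $p$, valuation $v$ and valuation ring $\mathcal O_K$. We put $|x|=q^{-v(x)}$ and $ac(x)=x\pi^{-v(x)}$. For $f\in\mathcal O_K[x_1,\dots,x_n]$ and a character $\chi$ of $\mathcal O_K^\times$, consider

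$$Z(s,f,\chi)=\int_{\mathcal O_K^n}\chi(ac\,f(x))\,|f(x)|^s\,|dx|,\qquad \operatorname{Re}(s)>0 .$$

In characteristic zero the corresponding integral is rational in $q^{-s}$, by work of Igusa [I1] and Denef [D]. Rationality in characteristic $p$ is a long-standing problem. Igusa proposed attacking it by iterated dilatations [I2]. In this way Zúñiga-Galindo treated semiquasihomogeneous polynomials [Z-G1] and polynomials that are non-degenerate for their Newton polyhedra [Z-G2]. For some degenerate families see [H-Y].

For $n\le3$, rationality follows from Igusa's original argument and embedded resolution of surfaces [C-J-S]. For $n=4$ that argument requires embedded resolution of a threefold in a fourfold, which the theorem of Cossart and Piltant [C-P] does not provide. Our main result settles this case.

**Theorem A.** *Let $f_1,\dots,f_l\in\mathcal O_K[x_1,\dots,x_4]$ be non-zero, and let $\chi_1,\dots,\chi_l$ be characters of $\mathcal O_K^\times$. Then*

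$$\int_{\mathcal O_K^4}\prod_{i=1}^l\chi_i(ac\,f_i(x))\,|f_i(x)|^{s_i}\,|dx|$$

*is a rational function of $q^{-s_1},\dots,q^{-s_l}$. For $l=1$ the real parts of its poles are negative rational numbers.*

**Theorem B.** (i) *Let $N_m$ be the number of common zeros modulo $\pi^m$ of finitely many polynomials in $\mathcal O_K[x_1,\dots,x_4]$. Then $\sum_m N_mT^m$ is rational.*

(ii) *$Z(s,f,\chi)$ is rational for every homogeneous $f$ in five variables.*

We do not obtain rationality for arbitrary $n$. It would follow from embedded resolution over the imperfect field $K$, and several resolution theorems have recently been announced. The preprint [T] claims embedded resolution over perfect fields. The report [JS] sketches resolution over perfect fields of large characteristic, and mentions an anonymous formalization for arbitrary characteristic. We have not verified these announcements and do not use them.

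The proof runs as follows. With three variables fixed, the solutions of $v(f)\ge m$ in the fourth form a union of balls. These balls are parametrized by threefolds, to which [C-P] applies. The difficulty is to decide which balls contain a point of $K$. Following an idea of Ore [O], we describe each ball by an additive polynomial, and then by congruences $y_j^p+\sum_iA_{ji}y_i+c_j\equiv0$. Theorem 3.1 makes one of these congruences smooth. Eliminating it leaves a shorter system of the same shape, because the non-additive errors are below the required precision.

The monomial substitutions we use go back to Zariski [Z]. Our first invariant is the order of a differential, as in Giraud [G] and Cossart [C]. The second is a slope of a characteristic polygon in Hironaka's sense [H]. The types in Section 4 are analogues of the monic forms in [C-P].

Section 2 sets up the domains of integration. Sections 3 and 4 prove Theorem 3.1. Theorem A is proved in Section 5 and Theorem B in Section 6.

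## 2. Constructible functions and cells

A *Presburger set* is a Boolean combination of subsets of $\mathbb Z^n$ defined by rational linear inequalities and congruences. A function on $\mathbb Z^n$ is *constructible* if, on each piece of a finite Presburger partition, it is a finite sum of terms $P(\lambda)q^{\ell(\lambda)}$. Here $P$ is a complex polynomial and $\ell$ is a rational affine form.

We use two standard facts (see [C-L, §4] and [C-G-H]). An absolutely convergent sum of a constructible function over some of its variables is constructible. The generating series of a constructible function on $\mathbb N^n$ is rational.

Let $\mathfrak u$ be an ultrafilter of Presburger sets. A function is *good* at $\mathfrak u$ if it agrees with a constructible function on some member of $\mathfrak u$, and *bad* otherwise.

**Lemma 2.1.** (i) *A function that is good at every $\mathfrak u$ is constructible.*

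(ii) *If an absolutely convergent sum $\sum_{j\in\mathbb Z}G(\lambda,j)$ is bad at $\mathfrak u$, then $G$ is bad at some ultrafilter lying over $\mathfrak u$.*

*Proof.* The space of ultrafilters is compact, which gives (i). Suppose $G$ is good at all ultrafilters over $\mathfrak u$. By compactness, $G$ is constructible on a Presburger set $S$ belonging to all of them. The projection of the complement of $S$ is not in $\mathfrak u$, so the sum is good. ∎

From now on, assertions involving the parameter $\lambda$ are meant to hold on some member of $\mathfrak u$. Rational affine forms in $\lambda$ then make up a finite-dimensional ordered $\mathbb Q$-vector space $\Lambda\supset\mathbb Q$. Its bounded elements are the constants, and $O(1)$ denotes a constant. Applying Lemma 2.1(ii) enlarges $\mathfrak u$ and $\Lambda$, and we keep the same notation.

**Definition 2.2.** A *cell* is a family of sets

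$$\{(w,x):\ v(w_i)=\gamma_i\ (1\le i\le t),\quad v(x_j)>\sigma_j\ (1\le j\le m)\},$$

where $\gamma_i,\sigma_j\in\Lambda$, the $\gamma_i$ take integer values, and $1,\gamma_1,\dots,\gamma_t$ are linearly independent. We call $x_j$ a *disc variable* of *radius* $\sigma_j$. Given an integrable function $\Phi(\lambda,w,x)$, the cell is *bad* if the integral of $\Phi$ over it is bad.

Put $w_0=\pi$ and $\Gamma=\mathbb Z+\sum\mathbb Z\gamma_i$. For $\gamma\in\Gamma$, let $w^\gamma$ be the Laurent monomial in $w_0,\dots,w_t$ of valuation $\gamma$. Let $R=\mathbb F_q[w^\Gamma]$. The *value* of $w^\gamma x^\alpha$ is $\gamma+\sum\alpha_j\sigma_j$.

By a *cone* we mean a convex cone $C\subset\Lambda$ generated by finitely many positive elements. A *series* is a formal $\mathbb F_q$-linear combination $H$ of monomials whose values lie in a translate of a cone. These values also lie in a lattice. By the lemmas of Gordan and Dickson they form a well-ordered set, whose minimum we call $\nu(H)$, and they lie in $\nu(H)+C$ for some cone $C$. The series form a domain with valuation $\nu$. Each series converges on the cell, and $v(H)\ge\nu(H)$ there.

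A series is *homogeneous* if all its monomials have the same value. The part of $H$ of value $\nu(H)$ is its *initial form*, an element of $R[[x]]$. If the initial form is non-zero at $x=0$, we call $H$ a *monomial up to a unit*. Then $H$ is invertible and $v(H)=\nu(H)$.

Every change of variables below replaces $w_i$ by a monomial up to a unit of the same value. It replaces $x_j$ by a series with $\nu\ge\sigma_j$ that has no term of value $\sigma_j$ free of disc variables. Such substitutions preserve series and monomials up to a unit, and they do not decrease $\nu$. Their Jacobians have absolute value $q^{\ell(\lambda)}$, so they do not affect goodness.

**Opening a variable.** Suppose a condition $v(x)>\sigma$ is replaced by $v(x)=\sigma$, and the integral is bad. Then $\sigma$ takes integer values. We obtain a bad cell, with a disc variable $x'$ in place of $x$, in one of three ways.

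* **(a)** If $\sigma\in\Gamma$, write $x=c_0w^\sigma+x'$, with $x'$ of radius $\sigma$.
* **(b)** If $\sigma$ has finite order $b\ge2$ modulo $\Gamma$, put $\Gamma'=\Gamma+\mathbb Z\sigma$ and $U=x^bw^{-b\sigma}$. The element $1$ is primitive in $\Gamma'$, so $\Gamma\oplus\mathbb Z\to\Gamma'$ has a splitting that fixes $1$. This gives an invertible monomial change $(w,x)\mapsto(w',U)$ fixing $\pi$. Write $U=c_0+x'$, with $x'$ of radius $0$.
* **(c)** If $\sigma\notin\mathbb Q\Gamma$, add $x$ to the $w_i$ and introduce a dummy variable $x'$ of radius $0$.

In (a) and (b), at least one $c_0\in\mathbb F_q^\times$ gives a bad cell. We write $R'$ for the new coefficient ring and $\operatorname{ord}$ for the order in the new disc variables. An unopened variable is its own new variable.

Apart from the dummy variable, opening identifies localizations of $R[x]$ and $R'[x']$. Hence differential operators of $R[x]$ over $\mathbb F_q$ extend to $R'[[x']]$. A non-zero homogeneous $H\in R[x]$ satisfies

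$$\operatorname{ord}H\le(\deg H)/b.\tag{2.1}$$

In (b) this holds because $H$ is a monomial times a polynomial in $U$. In (c), $H$ is a monomial and we take $b=2$. In (a), or if $x$ is not opened, we take $b=1$.

**Lemma 2.3.** *Let $H_1,\dots,H_n$ be series with $\nu(H_i)\ge m_i-O(1)$, where $m_i\in\Lambda$ takes integer values. If $\Phi$ is a fixed function of the elements $\pi^{-m_i}H_i$ modulo a fixed power $\pi^M$, then the cell is not bad.*

*Proof.* Write $w_i=\pi^{\gamma_i}\tilde w_i$ and $x_j=\pi^{\lfloor\sigma_j\rfloor+1}\tilde x_j$, with $\tilde w_i\in\mathcal O_K^\times$ and $\tilde x_j\in\mathcal O_K$. Each $\lfloor\sigma_j\rfloor+1-\sigma_j$ is a positive constant. Only finitely many values occurring in $H_i$ are below $m_i+M$, and they differ from $m_i$ by constants. Thus $\pi^{-m_i}H_i$ is congruent modulo $\pi^M$ to a Laurent polynomial in $\tilde w,\tilde x$ that is independent of $\lambda$. The integral is a constant times the volume of the cell. ∎

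## 3. Frobenius systems

Consider a cell with two disc variables $\xi,z$, of radii $\sigma,\rho$. A *Frobenius system* with *targets* $N_1,\dots,N_e\in\Lambda$ is a list

$$L_j(y)=y_j^p+\sum_{i=1}^eA_{ji}y_i+c_j\quad(1\le j\le e),\qquad \nu(A_{ji})+N_i/p\ge N_j,\tag{3.1}$$

where the $A_{ji}$ and $c_j$ are series. The *height* of a monomial of $c_j$ is its value minus $N_j$. Let $\nu(c)$ be the least height, and let $F=(F_1,\dots,F_e)$ be the part of $c$ of that height.

A translation $y\mapsto y+g$ by series replaces $c$ by $c+g^p+Ag$. A monomial is *visible* if it is not a $p$-th power. We call $c$ *reduced* if all its monomials of negative height are visible.

**Theorem 3.1.** *Let a Frobenius system on a bad cell with two disc variables be given. By translating $\xi,z,y$, increasing radii and opening variables, one can reach a bad cell with two disc variables on which one of the following holds:*

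1. *$\nu(c)\ge0$;*
2. *$c$ is reduced, $\nu(c)<0$, and $F$ has a monomial of degree at most one in $(\xi,z)$.*

The proof occupies this section and the next. When $\nu_0=\nu(c)<0$, choose a cone $C\ni-\nu_0$ such that the heights of $c$ lie in $\nu_0+C$ and the values in $A_{ji}$ lie in $N_j-N_i/p+C$.

**Lemma 3.2.** *A translation of $y$ makes $c$ reduced. It has the following property for all radii at least $(\sigma,\rho)$ and all $\tau\le0$. If the heights computed with those radii are at least $\tau$, they remain so. If moreover $\tau<0$, the visible monomials of height $\tau$ are unchanged.*

*Proof.* Let $g^p$ be the invisible part of $c$ of negative height. Replace $c$ by $c-g^p-Ag$, and repeat. The terms $Ag$ created at step $n$ have heights in $\nu_0/p^n+C$, and these heights lie in a fixed lattice. Since $C$ is rational polyhedral, they lie in $C$ for large $n$, and the process stops. For any of the radii considered, if $g^p$ has heights at least $\tau$, then $Ag$ has heights at least $\tau/p$. ∎

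A *position* is a bad cell with a reduced $c$ such that $\nu(c)<0$. The *derivatives* of $F$ are the series $\theta F_j$, where $\theta$ is one of

$$w_i\,\partial/\partial w_i\ \ (0\le i\le t),\qquad \partial_\xi,\qquad\partial_z .$$

Their least order in $(\xi,z)$ is the *order* of the position. It is finite because $F$ is non-zero and visible. After each substitution we apply Lemma 3.2. On initial forms, this just discards $p$-th powers.

Suppose Theorem 3.1 fails. Then $\nu(c)\ge0$ is never reached, and the least order $\mu$ of a reachable position is at least $1$. From now on we consider only reachable positions.

**Proposition 3.3.** *Give $\xi,z$ weights $(\alpha,\beta)$ equal to $(0,1)$, or to $(1,r)$ with $r\ge1$ rational. Let $F^0$ be the part of $F$ of least weight $W$, and assume $W>0$.*

*After translations that leave $F$ unchanged, there is $\delta>0$ with the following properties. The initial form $F^\delta$ of $c$ for the radii $(\sigma+\alpha\delta,\rho+\beta\delta)$ is $F^0$ plus terms of smaller weight. A new position is obtained by passing to these radii and opening some, possibly none, of $\xi,z$. Its initial form is the transform of $F^\delta$. Moreover, one of the following holds.*

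(I) *$F^\delta=F^0$, and at least one variable is opened.*

(II) *No substitution $\xi\mapsto\xi+\varphi$, $z\mapsto z+\psi(\xi)$ over $R$ turns $F^\delta$ into $F^0$ modulo $p$-th powers, if it is homogeneous for the new radii and adds only terms of smaller weight. (Thus $\varphi\in R$, and $\varphi=0$ if $\alpha=0$.)*

*Proof.* Put $C^*=C\smallsetminus\{0\}$. Let $\mathcal G$ be the set of triples $(\varphi,\psi,g)$ of translations of $\xi,z,y$ such that:

* $\varphi$ involves only $w$, has values in $\sigma+C^*$, and vanishes if $\alpha=0$;
* $\psi$ involves only $w$ and $\xi$, has weights below $\beta$, and has values in $\rho+C^*$;
* $g^p$ has heights in $\nu_0+C^*$.

These translations are closed under composition. They preserve $F$ and the conditions imposed on $C$. The set $\mathcal G$ is a product of copies of $\mathbb F_q$, hence compact. Each coefficient of the transformed $c$ depends on only finitely many coefficients of the triple.

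For $0<\delta\le\delta_1:=-\nu_0/W$, let $\mathcal G_\delta$ consist of the triples after which every monomial of $c$, of height $h$ and weight $d$, satisfies

$$h+d\delta\ge\nu_0+W\delta.\tag{3.2}$$

These sets are closed and decrease as $\delta$ grows. So some triple lies in all the non-empty ones. Apply it; by Lemma 3.2 we may assume that $c$ is reduced. Let $\delta_*$ be the least of $\delta_1$ and the elements $(h-\nu_0)/(W-d)$, taken over monomials with $d<W$. This minimum exists and lies in $C^*$. It is the largest $\delta$ with $\mathcal G_\delta\ne\emptyset$.

Partition the cell according to

$$\delta=\min\bigl(\delta_*,\ (v(\xi)-\sigma)/\alpha,\ (v(z)-\rho)/\beta\bigr)$$

and to the variables that attain this minimum. The middle term is omitted if $\alpha=0$. By Lemma 2.1 some piece is bad. On it we open the variables attaining the minimum, in either order. If $\delta=\delta_1$ we reach $\nu(c)\ge0$, which is excluded. If $\delta<\delta_*$ we are in case (I).

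Suppose $\delta=\delta_*<\delta_1$. A substitution as in (II) belongs to $\mathcal G$, since for the old radii its values exceed $\sigma$ and $\rho$ by positive multiples of $\delta_*$. Suppose it turned $F^\delta$ into $F^0$ modulo $p$-th powers. After Lemma 3.2, inequality (3.2) would be strict for all monomials with $d<W$. This contradicts the maximality of $\delta_*$. ∎

We call this passage a *move*. Unless stated otherwise, $\xi$ is opened first. A move is a *wall move* if (II) holds and every opening is of kind (a).

We say that $\xi$ is *contracted* if it is opened in kind (b) or (c), or if it is opened in case (I). Then we may use (2.1) with $b\ge2$. Indeed, in case (I) every polynomial in $\xi$ that we derive from $F^\delta$ is weighted homogeneous, hence a monomial.

**Lemma 3.4.** *Let $h=z^d+h_1z^{d-1}+\dots+h_d\in R[\xi,z]$ be homogeneous, with $\deg h_i\le ri$. In case (I) assume it is also weighted homogeneous. Suppose $h$ is not of the form $(z-g)^d$ with $g\in R[\xi]$. For $g'\in R'[[\xi']]$, write $h(z+g')=\sum h_i'z^{d-i}$ and put $\kappa=\min_{i\ge1}(\operatorname{ord}h_i')/i$. Then*

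$$\lfloor\kappa\rfloor\le r/b,\qquad \kappa\le r/b+1/2 .$$

*If $p=2$, $b\ge2$ and $r<3$, then also $\kappa\le3/2$.*

*Proof.* Suppose $h$ has two distinct roots. The polynomial whose roots are the differences of the roots of $h$ then has a non-zero non-leading coefficient. This coefficient is invariant under translation and is isobaric, of some weight $n$, in the $h_i$. By (2.1), $\kappa n\le rn/b$.

Otherwise $h$ is a power of $z^Q-B$, where $Q>1$ is a power of $p$ and $B\in R[\xi]$ is not a $p$-th power. Then $\deg B\le rQ$ and $\kappa Q=\operatorname{ord}(B-g'^Q)$. Choose a derivative $\theta B\neq0$, of order $n\le rQ/b$. Since $\theta$ kills $g'^Q$, we have $\kappa Q\le n+1$. Since $\theta$ also kills $\xi'^{\lfloor\kappa\rfloor Q}$, we have $\lfloor\kappa\rfloor Q\le n$. Under the last hypothesis, $n$ is less than the integer $3Q/2$. ∎

## 4. Proof of Theorem 3.1

We shall show that no position of order $\mu$ exists. By minimality of $\mu$, every derivative of $F^\delta$ has order at least $\mu$ after any move.

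**Lemma 4.1.** *Suppose some derivative $h$ of $F^\delta$ has degree $\mu$ in $z$, with leading coefficient of order $0$. Then $z$ is unopened or is opened in kind (a). Moreover, either the move is a wall move or $\xi$ is contracted.*

*Proof.* Setting $\xi'=0$ in $h$ gives a homogeneous polynomial in $z$ of degree $\mu$ and order at least $\mu$. By (2.1), $z$ is not of kind (b) or (c). In case (I) with $\xi$ unopened, this polynomial would be a monomial in the opened variable $z$, and so would have order $0$. ∎

Let $F_{[d]}$ be the part of $F$ of degree $d$ in $(\xi,z)$. At a position of order $\mu$, the least degree $\omega$ occurring in $F$ is $\mu$ or $\mu+1$. All exponents of $\xi$ and $z$ in $F_{[\mu]}$ are divisible by $p$.

**Lemma 4.2.** *Perform a move with weights $(1,1)$ from a position of order $\mu$. If it is not a wall move, then all derivatives of $F_{[\omega]}$ of degree $\mu$ are multiples of $\ell^\mu$, for a single homogeneous linear form $\ell$ in $\xi,z$.*

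*Proof.* Interchanging the variables if necessary, we may assume that $\xi$ is contracted. Let $h\ne0$ be a derivative of $F^\delta$, taken with respect to a $w_i$ if $\omega=\mu$, and with respect to $\xi$ or $z$ if $\omega=\mu+1$. It has total degree at most $\mu$.

If its degree in $z$ is $d$, its $d$-th Hasse derivative in $z$ shows that $\operatorname{ord}h\le d+(\mu-d)/2$. Hence $d=\mu$. Lemma 4.1, and then Lemma 3.4 with $r=1$ and $\kappa\ge1$, show that $h$ is a multiple of $(z-g)^\mu$ with $\deg g\le1$. Two such polynomials $g$ agree at $\xi'=0$, so they are equal by (2.1). Now take the parts of top degree. ∎

### Types and slopes

We consider the pairs $(k,a)=(\mu,0),(\mu,1)$ when $p\mid\mu$, and $(k,a)=(\mu+1,0)$ when $p\nmid\mu+1$. We omit the factors $w^\gamma$ when naming monomials. A *lower monomial* $(l,i)$ is a monomial $\xi^lz^{k-i}$ with $i\ge1$.

A position has *type* $(k,a)$ if $\xi^a$ is the least power of $\xi$ occurring with $z^k$ in $F$, and all lower monomials satisfy $l>a+i$. Its *slope* $r>1$ is the maximum of $\min(l-a)/i$ over the homogeneous substitutions $z\mapsto z+g(\xi)$ with $\operatorname{ord}g\ge2$. Substitutions with a linear term give a minimum of at most $1$, so allowing them changes nothing. Finite slopes lie in $\frac1{k!}\mathbb Z$. An infinite slope is attained, by compactness.

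Suppose $r$ is finite. Choose coordinates attaining it and move with weights $(1,r)$. Then

$$F^\delta=\sum_{i=0}^ke_i(\xi)z^{k-i},\qquad\deg e_i\le a+ri .\tag{4.1}$$

Up to a monomial factor from $R$, some derivative of $F^\delta$ is a polynomial $h$ that is monic of degree $\mu$ in $z$, with $\deg h_i\le ri$. By Lemma 4.1, either we have a wall move ($b=1$) or $\xi$ is contracted ($b\ge2$).

To *recenter* (4.1) is to substitute $z\mapsto z+g$, with $g\in R[\xi]$ homogeneous of degree at most $r$, and to discard $p$-th powers. The degree bounds persist. By maximality of $r$, after any recentering

$$\deg e_i=a+ri\quad\text{for some }i\ge1.\tag{4.2}$$

Let $F'$ be the new initial form, after any further homogeneous translation of $z$ that preserves the cell. It arises from $F^\delta$ by rewriting $\xi$ and substituting $z\mapsto z+g'$, with $g'\in R'[[\xi']]$. Let $a'$ be the least exponent of $\xi'$ occurring with $z^k$ in $F'$.

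If $k=\mu+1$, then $a'=0$. If $k=\mu$, then $a'\le1$, since $e_0$ has a derivative of order $0$. Moreover, $a'>a$ is possible only in kind (b) with $p\mid b$, because otherwise $\Gamma\cap p\Gamma'=p\Gamma$.

We say that $F'$ satisfies $(T_\tau)$ if all its lower monomials have $l\ge\tau i$, and have $l\ge\tau i+1$ whenever $p\mid i$ and $p\nmid l$. For integer $\tau$, the second condition follows from the first. We shall use the hypothesis

$$\lfloor\tau\rfloor>r/b,\qquad\text{or}\qquad p=2,\ b\ge2,\ r<3,\ \tau>3/2 .\tag{4.3}$$

**Lemma 4.3.** (i) *After a wall move with $a'=a$, the form $F'$ has a lower monomial with $l<a+ri$.*

(ii) *If $k=\mu$ and $\partial_zF^\delta\ne0$, then $F'$ has a lower monomial with $p\nmid i$ and $l\le(a+ri)/b$.*

(iii) *Suppose $k=\mu$ and $\partial_zF^\delta=0$, and assume $(T_\tau)$ and (4.3). After recentering, every non-zero $e_i$ with $i\ge1$ has degree at least $b\tau i$.*

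*In particular, for $k=\mu$, conditions $(T_\tau)$ and (4.3) imply*

$$b\tau\le r+a.\tag{4.4}$$

*Proof.* (i) Otherwise all monomials of $F'$ have weight at least $a+rk$. This remains true if we delete from $g'$ its terms of degree at least $r$. Then $F'$ has no terms of larger weight, and its part of weight $a+rk$ is $F^0$. This contradicts (II).

(ii) The leading coefficient of $\partial_zF^\delta$ is a multiple of some $e_i$ with $p\nmid i$. Translating $z$ does not change it. Apply (2.1).

(iii) Since $\partial_zF^\delta=0$, only indices $i$ divisible by $p$ occur, and differentiating $F^\delta$ commutes with translating $z$. By $(T_\tau)$, the coefficient of $z^{k-i}$ in each $(\theta F^\delta)(z+g')$ has order at least $\tau i$. Lemma 3.4 and (4.3) give $h=(z-g)^k$.

Recenter so that $g=0$. Then $\operatorname{ord}g'\ge\tau$, so the same bounds hold with $g'$ replaced by $0$. Thus $\operatorname{ord}\theta e_i\ge\tau i$ for all $\theta$. A non-zero visible $e_i$ has a non-zero derivative, to which (2.1) applies.

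Inequality (4.4) follows from (ii), (iii) and (4.2). ∎

### The six steps

**Step 1.** *A position with $F_{[\mu]}\neq0$ has type $(\mu,0)$ after a homogeneous linear change.*

Move with weights $(1,1)$. By (II), a wall move would produce a visible monomial of degree less than $\mu$. So Lemma 4.2 applies, and we take $z=\ell$.

**Step 2.** *A position of type $(\mu,0)$ has slope $r\ge2$. If $r=2$, then in coordinates attaining it there is no lower monomial $(2i,i)$ with $p\nmid i$.*

Take a counterexample of least slope and move with weights $(1,r)$. A wall move would lower the slope, by Step 1 and Lemma 4.3(i). So $\xi$ is contracted.

If $\partial_zF^\delta\ne0$, Lemma 4.3(ii) gives a lower monomial with $p\nmid i$ and $l\le i$. Then $\partial_zF'$ has order less than $\mu$, which is impossible. Hence $\partial_zF^\delta=0$, and our counterexample must have $r<2$. Condition $(T_1)$ always holds, since the new order is at least $\mu$. Now (4.4) gives $r\ge2$, a contradiction.

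Call a position of order $\mu$ *flat* if the parts of degree $\mu$ of all derivatives of $F$ are multiples of one $\ell^\mu$, with $\ell$ homogeneous. For $\ell=z$, this says that $F_{[\mu]}+F_{[\mu+1]}$ involves only $z^\mu$ and $\xi z^\mu$ (if $p\mid\mu$) and $z^{\mu+1}$ (if $p\nmid\mu+1$). A flat position therefore has one of the three types.

**Step 3.** *Every position of order $\mu$ is flat.*

Suppose first that $F_{[\mu]}\ne0$, and use the coordinates of Step 1. If the position is not flat, it has a lower monomial $(i+1,i)$. Substitutions with $\operatorname{ord}g\ge2$ leave $F_{[\mu+1]}$ unchanged, since $p\mid\mu$. This contradicts Step 2.

If $F_{[\mu]}=0$, move with weights $(1,1)$. Unless this is a wall move, Lemma 4.2 gives flatness. After a wall move, (II) shows that $F'_{[\mu]}\ne0$, so the new position is flat. Since $F'_{[\mu+1]}=F_{[\mu+1]}$, and $\Gamma$ and $\rho-\sigma$ are unchanged, the old position is flat too.

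In particular, the move (4.1) from type $(\mu,a)$ leads to type $(\mu,a')$, after a linear translation of $z$.

**Step 4.** *A position of type $(\mu,1)$ has coordinates in which each lower monomial satisfies $l>1+3i/2$ or $(l,i)=(4,2)$.*

A counterexample has slope at most $3/2$, and any position of this type with slope less than $3/2$ is a counterexample. Take one of least slope $r$ and move with weights $(1,r)$. By Lemma 4.3(i), this is not a wall move with $a'=1$. Two possibilities remain.

* If $\xi$ is contracted, then $\partial_zF^\delta=0$ as in Step 2, and $(T_1)$ holds.
* If we have a wall move with $a'=0$, then Step 2 gives $(T_2)$. Step 2 also excludes the monomial of Lemma 4.3(ii), which would have $l\le2i$. So again $\partial_zF^\delta=0$.

In both cases Lemma 4.3(iii) applies with $b\tau\ge2$. After recentering, each non-zero $e_i$ with $i\ge1$ has $p\mid i$ and

$$2i\le\deg e_i\le1+ri\le1+3i/2 .$$

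By (4.2) such an $e_i$ exists. Hence $r=3/2$, and only $i=2$ occurs. The recentering has degree less than $r$, so it does not alter $F^0$. Thus $(4,2)$ is the only lower monomial of $F^0$, and the position was not a counterexample.

**Step 5.** *No position has type $(\mu,0)$ or $(\mu,1)$.*

If the slope is infinite, we may assume that $z^k$ divides $F$, and we move with weights $(0,1)$. By Lemma 4.1 this is a wall move. The coefficient of $z^k$ is unchanged, and by (II) the new slope is finite.

So we may choose a position of finite slope for which $(\phi,a,r)$ is lexicographically least, where $\phi=\lfloor r\rfloor+a$. By Step 2, $\phi\ge2$. Move with weights $(1,r)$, and let $r',\phi'$ be the new invariants. In suitable coordinates $(T_n)$ holds for each integer $n\le r'$. So either $n\le r/b$ or (4.4) applies. Consequently

$$\lfloor r'\rfloor\le\lfloor\phi/b\rfloor .\tag{4.5}$$

A wall move with $a'=a$ lowers $r$, by Lemma 4.3(i). A wall move with $a'<a$ has $\phi'\le\phi$, by (4.5). Both contradict minimality, so $b\ge2$. If $\phi\ge3$, then $\phi'\le\lfloor\phi/2\rfloor+1<\phi$. Hence $\phi=2$, and so $r+a<3$.

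We claim that $(T_\tau)$ and (4.3) hold for some $\tau>3/2$. If $a'=0$, Step 2 allows $\tau=2$. If $a'=1$, Step 4 gives $(T_\tau)$ for some $\tau>3/2$, and (4.3) holds for one of two reasons:

* if $a=1$, then $r<2\le b$;
* if $a=0$, then $p\mid b$, so either $p=2$ or $r<3\le b$.

Now (4.4) gives $3<b\tau\le r+a<3$, a contradiction.

**Step 6.** *No position has type $(\mu+1,0)$.*

By Steps 3 and 5, every position of order $\mu$ has this type after a linear change. As in Step 5, some position has finite slope. Take one of least slope $r$ and move with weights $(1,r)$. By Lemma 4.3(i), $\xi$ is contracted.

For a suitable $g'$, all lower monomials of $F'$ have $l\ge ri$. Here $h$ is a derivative with respect to $z$, so it satisfies $\kappa\ge r>r/2+1/2$. By Lemma 3.4 we may recenter so that $h=z^\mu$. Then $\operatorname{ord}g'\ge r$, and we may replace $g'$ by $0$.

Choose $e_i\ne0$ with $i\ge1$. Its non-zero derivatives have order at least $\lceil ri\rceil-1$ and at most $ri/2$. As $r>1$, this forces $i=1$ and $\deg e_1\le2$, and all derivatives of $e_1$ vanish at $\xi'=0$.

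However, a non-zero entry of $e_1$ is either a visible monomial or a combination of $w^\gamma$ and $w^{\gamma'}\xi^2$ with $\gamma-\gamma'\notin2\Gamma$. In both cases one of its derivatives is a non-zero monomial. For the binomial, use $\partial_\xi$ if $p$ is odd, and a suitable $w_j\partial/\partial w_j$ if $p=2$. A monomial has order $0$, since $\xi$ was opened. This contradiction proves Theorem 3.1. ∎

*Remark.* The exception in Step 4 reflects a real jump of the slope. For $p=2$, a wall move can turn $\xi z^2+w^\gamma\xi^4$, of slope $3/2$, into $(w^{\gamma'}+\xi)z^2+w^\gamma\xi^4$ with $\gamma'\equiv\gamma \pmod{2\Gamma}$. The latter has slope $5/2$.

## 5. Proof of Theorem A

**Proposition 5.1.** *Let a Frobenius system (3.1) on a cell with two disc variables be given. Let $\Phi$ be an integrable function on the product of the cell with $K^e$, vanishing unless $v(L_j)\ge N_j$ for all $j$. If its integral is bad, then a change of variables yields a bad cell on which $w,\xi,z,y$ are series and*

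$$\nu(L_j)\ge N_j-O(1)\quad\text{for all } j.$$

*Proof.* We use induction on $e$, the case $e=0$ being trivial. Apply Theorem 3.1 to $\int\Phi\,|dy|$.

Suppose $\nu(c)\ge-D$ with $D\ge0$. On the support of $\Phi$ we then have

$$v(y_i)\ge(N_i-D)/p\quad\text{for all } i.\tag{5.1}$$

Otherwise, for an index $i$ minimizing $v(y_i)-N_i/p$, the term $y_i^p$ would dominate in $L_i$. If $D$ can be taken constant, we make each $y_i$ a disc variable of radius $(N_i-D-1)/p$, and we are done.

Assume then that $D=-\nu(c)$ exceeds every constant, and that $F_1$ has a monomial of degree at most one. There are two cases.

* If $F_1(0,0)=0$, then $v(y_1)>(N_1-D)/p$ on the support. Make $y_1$ a disc variable of that radius. Let $u$ be one of $\xi,z$ that occurs linearly in $F_1$.
* Otherwise $F_1(0,0)$ is a multiple of $w^\gamma$ with $\gamma\notin p\Gamma$, and $v(y_1)=\gamma/p$ on the support. Open $y_1$ in kind (b), writing $y_1^pw^{-\gamma}=c_0+u$. Since $\Phi$ does not vanish identically on a bad cell, $c_0w^\gamma=-F_1(0,0)$.

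In both cases we have a cell with three disc variables, one of which is $u$, of radius $\sigma$ say. Put $\tilde c_j=L_j(y_1,0,\dots,0)$. Then $\nu(\tilde c_j)\ge N_j-D$, with equality for $j=1$. The initial form of $\tilde c_1$ has no constant term and has a linear term in $u$. By the formal implicit function theorem, we can translate $u$ so that $\tilde c_1$ is $u$ times a monomial up to a unit. The inequality $v(L_1)\ge N_1$ and (5.1) now give, on the support,

$$v(u)\ge\sigma+D-D/p.\tag{5.2}$$

Let ${}^\circ$ denote evaluation at $u=0$, and let $B_j=(\partial\tilde c_j/\partial u)^\circ$. Then $B_1$ is a monomial up to a unit, and $\nu(B_j/B_1)\ge N_j-N_1$. Define

$$\varepsilon=B_1u+\sum_{i\ge2}A_{1i}^\circ y_i,\qquad L_j'=y_j^p+\sum_{i\ge2}\Bigl(A_{ji}^\circ-\frac{B_j}{B_1}A_{1i}^\circ\Bigr)y_i+\tilde c_j^{\,\circ}\quad(j\ge2).$$

The $L_j'$ form a Frobenius system with targets $N_j$ over the two disc variables other than $u$. We have

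$$L_1=\varepsilon+E_1,\qquad L_j=L_j'+(B_j/B_1)\varepsilon+E_j\quad(j\ge2),\tag{5.3}$$

where $E_j$ collects the terms of $\tilde c_j$ divisible by $u^2$ and the terms $(A_{ji}-A_{ji}^\circ)y_i$. By (5.1) and (5.2),

$$v(E_j)\ge N_j+D-2D/p\ge N_j .\tag{5.4}$$

Hence $v(\varepsilon)\ge N_1$ and $v(L_j')\ge N_j$ on the support.

Replace $u$ by $\varepsilon$, taken as a disc variable of radius $N_1-1$, and extend $\Phi$ by zero where necessary. Apply the induction hypothesis to $\int\Phi\,|d\varepsilon|$, and adjoin $\varepsilon$ to the resulting cell. There $\nu(L_j')\ge N_j-O(1)$. The argument for (5.1) gives the same bound for $\nu(y_i)$, and then (5.2) holds for $\nu(u)$. So the substitution for $u$ maps into its disc, and (5.4) holds for $\nu$. The proposition follows from (5.3). ∎

### Reduction to a threefold

For $m\in\mathbb Z^l$, let $I(m)$ be the integral of $\prod\chi_i(ac\,f_i)$ over the points of $\mathcal O_K^4$ at which $v(f_i)=m_i$ for all $i$. It suffices to prove that $I$ is constructible. The assertion on poles then follows because $\sum|I(m)|\le1$.

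Write $x=(x_1,x_2,x_3)$ and $y=x_4$. After substitutions $x_i\mapsto x_i+y^{d_i}$, each $f_i$ is a constant $b_i$ times a polynomial monic in $y$. Put $f_0=y$, $b_0=1$, $m_0=0$ and $f=\prod_{i\ge0}f_i/b_i$.

The non-regular locus of the reduced hypersurface $f=0$ has dimension at most two. Choose a non-zero $\Delta\in K[x]$ vanishing on its projection. Let $I(m,j)$ be the contribution to $I(m)$ of the set $v(\Delta)=j$.

Near a $K$-point with $\Delta\ne0$, all the $f_i$ are units times powers of one local coordinate. By compactness, $I(\cdot,j)$ is constructible for each fixed $j$. By Lemma 2.1, it remains to rule out that $I(m,j)$ is bad at an ultrafilter at which $j$ exceeds every constant. Suppose that it is.

Fix $x\in\mathcal O_K^3$. Each $y\in K$ with $v(f_i)\ge m_i$ for all $i\ge0$ lies in a unique maximal ball $\{\eta\in\overline K:v(\eta-y)\ge\rho\}$ on which these inequalities hold. This ball contains a root of $f$, and $\rho\in\frac1{M}\mathbb Z$ with $M=(\deg_yf)!$. By Newton polygon factorization at $y$, the roots in the ball are the roots of a monic factor $g\in K[y]$ of $f$, of some degree $d\ge1$.

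Conversely, a pair $(g,\rho)$ describes a maximal ball, possibly without $K$-points, exactly when the following conditions hold. Here $\alpha,\alpha'$ run over the roots of $g$.

1. $v(\alpha-\alpha')\ge\rho$.
2. $v(\alpha-\beta)<\rho$ for all roots $\beta$ of $f/g$.
3. $\rho$ is the least number such that, for all $i\ge0$,
$$v(b_i)+\frac1d\sum_{\alpha}\ \sum_{f_i(\beta)=0}\min(\rho,v(\alpha-\beta))\ge m_i .$$

Roots are counted with multiplicity. These are Presburger conditions on $m$, on $M\rho$, and on the valuations of the coefficients of the corresponding polynomials $\prod(X-(\alpha-\beta))$. Those coefficients are polynomials in $x$ and the coefficients of $g$.

Let $\alpha_1,\dots,\alpha_d$ be the roots of $g$, and put

$$Q(y)=\prod_{\substack{n_1,\dots,n_d\in\mathbb F_p\\ n_1+\dots+n_d=1}}\Bigl(y-\sum n_i\alpha_i\Bigr)^p=y^{p^d}+\sum_{i=1}^{d}a_iy^{p^{i-1}}+c .$$

The product has this shape because, for indeterminate $\alpha_i$, its roots form a coset of an $\mathbb F_p$-vector space. By symmetry, the $a_i$ and $c$ are polynomials in the coefficients of $g$. Under condition 1, the ball is defined by $v(Q(y))\ge p^d\rho$, and

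$$v(a_i)\ge(p^d-p^{i-1})\rho .\tag{5.5}$$

The scheme of pairs $(x,g)$, with $g$ a monic factor of $f$ of degree $d$, is finite over $\mathbb A^3_K$. It is étale where $\operatorname{Res}(g,f/g)\ne0$, and so at every point satisfying condition 2. Let $Y$ be the reduced closure of this open set. Call the following functions on $Y$ *marked*: $\Delta$, the resultant, the $a_i$, and the coefficients occurring in conditions 1–3.

We use two published theorems.

* A reduced separated quasi-excellent Noetherian scheme of dimension at most three has a proper regular modification that is an isomorphism over its regular locus [C-P, Theorem 1.1].
* A closed subset of dimension at most two in a regular excellent scheme becomes a strict normal crossings divisor under a proper regular modification that is an isomorphism outside it [C-J-S].

We obtain $Y'\to Y$ such that, on each component, the non-zero marked functions vanish along a common strict normal crossings divisor. The map $Y'\to\mathbb A^3$ is étale off this divisor.

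A regular $K$-point is smooth. Hence the points of $Y'(K)$ above $\mathcal O_K^3$ form a compact three-dimensional analytic manifold. Partition it into finitely many charts with coordinates $\zeta\in(\pi\mathcal O_K)^3$. We arrange that $x$ and the coefficients of $g$ lie in $\mathcal O_K[[\zeta]][1/\pi]$. We also arrange that the Jacobian of $x$ and each non-zero marked function is a constant times a monomial times a unit of $\mathcal O_K[[\zeta]]$.

Thus $I(m,j)$ is an absolutely convergent sum over $d$, the charts, $\rho$ and the $v(\zeta_i)$. By Lemma 2.1, some summand is bad at an extension of our ultrafilter, and conditions 1–3 hold there. Since $j=v(\Delta)$ exceeds every constant, so does some $v(\zeta_i)$, say $v(\zeta_1)$. Take $w_1=\zeta_1$, and open $\zeta_2$ and $\zeta_3$. This gives a bad cell with two disc variables, on which the non-zero marked functions are monomials up to a unit.

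### Conclusion

Put $y_1=y$ and introduce variables $y_2,\dots,y_d$. Set

$$L_i=y_i^p-y_{i+1}\ \ (i<d),\qquad L_d=y_d^p+\sum_{i=1}^da_iy_i+c,\qquad N_i=p^i\rho .$$

By (5.5) this is a Frobenius system. Suppose $v(L_i)\ge N_i$ for $i<d$. Then $v(y^{p^{i-1}}-y_i)\ge p^{i-1}\rho$ for all $i$, and therefore

$$v(Q(y)-L_d)\ge N_d .\tag{5.6}$$

So integration over the $K$-points of the ball may be replaced by integration over $\{v(L_i)\ge N_i\text{ for all } i\}$. This changes the integral only by the factor $\prod_{i<d}q^{-\lceil N_i\rceil}$.

Proposition 5.1 gives a bad cell on which $\nu(L_i)\ge N_i-O(1)$. As in (5.6), $\nu(Q(y))\ge p^d\rho-O(1)$.

Extend $\nu$ to an algebraic closure of the fraction field of the ring of series. The marked functions satisfy $\nu=v$, so conditions 1–3 hold for $\nu$. By condition 1, $\nu(y-\alpha)\ge\rho-O(1)$ for every root $\alpha$ of $g$. Condition 3 then gives

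$$\nu(f_i)\ge m_i-O(1)\qquad(0\le i\le l).$$

The integrand depends only on the elements $\pi^{-m_i}f_i$ and $\pi^{-\lceil N_i\rceil}L_i$ modulo a fixed power of $\pi$. By Lemma 2.3 the cell is not bad. This contradiction proves Theorem A. ∎

## 6. Poincaré series and forms in five variables

**Proof of Theorem B.** (i) Discard any zero polynomials and take all characters trivial. Then

$$N_m=q^{4m}\sum_{m_1,\dots,m_l\ge m}I(m_1,\dots,m_l).$$

This function of $m$ is constructible by Section 5.

(ii) Let $f$ have degree $d$. Then $(1-q^{-5-ds})Z(s,f,\chi)$ is the integral over the vectors having a unit coordinate. On the part where $x_i$ is the first unit coordinate, divide the other coordinates by $x_i$. That part contributes $\int_{\mathcal O_K^\times}\chi^d\,|dx_i|$ times the zeta function of the four-variable polynomial

$$f(\pi x_1,\dots,\pi x_{i-1},1,x_{i+1},\dots,x_5).$$

Theorem A applies to it. ∎

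The restriction to four variables enters in two places: the resolution of the threefolds $Y$, and the limit of two disc variables in Theorem 3.1. The elimination in Proposition 5.1 does not depend on the dimension.
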